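\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.15in]{geometry}

\newcommand\bN{\mathbb{N}}
\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\bE{\mathbb{E}}
\newcommand\GG{\mathcal{G}}
\newcommand\WW{\mathcal{W}}
\newcommand\sse{\subseteq}
\DeclareMathOperator\Diff{Diff}
\DeclareMathOperator\Lip{Lip}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\cost{cost}
\DeclareMathOperator\Cost{Cost}
\DeclareMathOperator\Int{Int}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\newtheorem*{claim*}{Claim}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Critical regularity on all compact manifolds}
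\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{critical regularity; algebraic smoothing; Thompson's group; infinite simple group}

\begin{abstract}
Let $\alpha\ge1$ be a real number. We construct a continuum of finitely generated groups that act faithfully by $C^\alpha$ diffeomorphisms on every manifold, and that have no faithful $C^\beta$ action on any compact manifold, of any dimension, when $\beta>\alpha$. We construct a second continuum of groups that act faithfully on every manifold in each regularity below $\alpha$, and on no compact manifold in regularity $\alpha$. All of these groups have simple commutator subgroups. Finitely generated groups of the second kind exist for $\alpha=\infty$ as well, which answers a question of Kim and Koberda. The main tool is a finiteness theorem for $C^1$ actions of Thompson-like groups on compact manifolds.
\end{abstract}

\maketitle
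\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $M$ be a compact smooth manifold of positive dimension. We allow $M$ to have boundary, and to be disconnected or non-orientable. For a real number $\alpha\ge1$, let $\Diff^\alpha(M)$ be the group of $C^{\lfloor\alpha\rfloor}$ diffeomorphisms of $M$ whose derivatives of order $\lfloor\alpha\rfloor$ are H\"older of exponent $\alpha-\lfloor\alpha\rfloor$. For $\alpha<1$, we let this symbol stand for the group of bi-Lipschitz homeomorphisms; compare \cite[Remark 1.2]{KK}. We write $\GG^\alpha(M)$ for the set of isomorphism types of countable subgroups of $\Diff^\alpha(M)$, and we put
\[
\GG^\alpha=\bigcup_{M\text{ compact}}\GG^\alpha(M).
\]
This paper concerns the extent to which the finitely generated subgroups of $\Diff^\alpha(M)$ determine $\alpha$.

\begin{que}\label{que:main}
Let $M$ be a compact manifold, and let $\alpha\ge1$.
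\begin{enumerate}
\item Is there a finitely generated group in $\GG^\alpha(M)\setminus\bigcup_{\beta>\alpha}\GG^\beta(M)$?
\item Is there a finitely generated group in $\bigcap_{\beta<\alpha}\GG^\beta(M)\setminus\GG^\alpha(M)$? What if $\alpha=\infty$?
\end{enumerate}
\end{que}

For the interval and the circle, Kim and Koberda~\cite{KK} answered both parts affirmatively for all finite $\alpha$, and produced continua of finitely generated groups and of countable simple groups. They left the case $\alpha=\infty$ open \cite[Question 7.1(2)]{KK}. Mann and Wolff~\cite{MW} found a second approach in dimension one, through differentiable rigidity. For nilpotent groups acting on one--manifolds, see~\cite{EK} and its references.

The first examples in higher dimensions are due to Escayola and Nyberg-Brodda~\cite{ENB}, who settled part (1) for spheres and real projective spaces. Their groups depend on the manifold. Their proof uses the rigidity of projective lattice actions~\cite{BRHW}, and they point out that no comparable input is available for other manifolds. To our knowledge, part (1) was open for all other connected manifolds of dimension at least two.

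\subsection{Summary of results}
We answer Question~\ref{que:main} for every $M$ and every $\alpha$. In fact, our groups cannot be smoothed even after one changes the manifold and raises its dimension.

\begin{mainthm}
Let $M$ be a compact manifold.
\begin{enumerate}
\item For every $\alpha\in[1,\infty)$, there are continuum many finitely generated groups, and continuum many countable simple groups, in each of
\[
\GG^\alpha(M)\setminus\bigcup_{\beta>\alpha}\GG^\beta,\qquad
\bigcap_{\beta<\alpha}\GG^\beta(M)\setminus\GG^\alpha.
\]
\item There are continuum many finitely generated groups in $\bigcap_{\beta<\infty}\GG^\beta(M)\setminus\GG^\infty$.
\end{enumerate}
All of these groups can be chosen independently of $M$.
\end{mainthm}

For a compact interval $I$, let $\Diff_0^\alpha(I)$ denote the group of $C^\alpha$ diffeomorphisms of $\bR$ that are the identity outside $I$. Our examples are subgroups of these groups. The case $\alpha=1$ thus includes a finitely generated group of homeomorphisms of the interval with no faithful $C^1$ action on any compact manifold.

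\begin{rem}\label{rem:radial}
The group $\Diff_0^\alpha(I)$ embeds into $\Diff^\alpha(M)$ for every $M$. Indeed, we may take $I=[1,2]$ and let $g$ act in a chart by $x\mapsto g(|x|)x/|x|$.
\end{rem}

\begin{rem}
Compactness cannot be dropped from the definition of $\GG^\beta$, since every countable group is the deck group of a covering of noncompact surfaces.
\end{rem}

The method also separates finer regularities. A \emph{concave modulus} is a concave homeomorphism $\omega$ of $[0,\infty)$. A map is $C^{k,\omega}$ if it is $C^k$ and its derivatives of order $k$ locally have modulus of continuity $O(\omega)$.

\begin{thm}\label{thm:moduli}
Let $k\ge1$ be an integer, and let $\mu$ and $\omega$ be concave moduli satisfying
\[
\limsup_{s\to0}\mu(s)/\omega(s)=\infty.
\]
Then there is an eleven--generator group $G\le\Diff_0^{k,\mu}(I)$ with the following properties.
\begin{enumerate}[(i)]
\item The group $[G,G]$ is infinite and simple.
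\item For every compact manifold $M$, every homomorphism $[G,G]\to\Diff^{k,\omega}(M)$ is trivial.
\end{enumerate}
\end{thm}

The hypothesis is optimal, because $\Diff^{k,\mu}(M)\le\Diff^{k,\omega}(M)$ whenever it fails.

Part (1) of the Main Theorem and Theorem~\ref{thm:moduli} rest on a general statement about $C^1$ actions, the Finite Shadow Lemma (Lemma~\ref{lem:shadow}). It also has the following consequence for Thompson's group $F$.

\begin{cor}\label{cor:analytic}
Every real-analytic action of $F$ on a compact real-analytic manifold has abelian image.
\end{cor}

\subsection{Notes and references}
\subsubsection{Fast diffeomorphisms}
The idea of recording a regularity in the number of iterates needed to cross each of a sequence of intervals is from~\cite{KK}. So is the passage to simple groups, which builds on~\cite{KKL}. Our contribution is to make this idea work for actions in arbitrary dimension. General moduli on one--manifolds are treated in \cite[Theorem 1.4]{KK}, where $\mu/\omega$ must outgrow all powers of $\log(1/s)$, and in~\cite{MW}, for moduli that allow Sternberg linearization.

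\subsubsection{Shadows}
Actions of full homeomorphism and diffeomorphism groups are governed by finite configurations of points; see Hurtado~\cite{Hurtado} and Chen--Mann~\cite{CM}. Those results go through automatic continuity, which gives no information about countable groups. The Finite Shadow Lemma is a countable substitute. For $C^1$ actions of $F$ on an interval, a semiconjugacy theorem is due to Brum, Matte Bon, Rivas and Triestino~\cite{BMRT}. Point stabilizers in continuous actions of such groups were studied by Le Boudec and Matte Bon~\cite{LBMB}.

\subsubsection{Classical tools}
Lemma~\ref{lem:sqrt} is an application of Enflo's inequality for cubes~\cite{Enflo}. Lemma~\ref{lem:thurston} adapts the proof of Thurston Stability~\cite{Thurston}; see~\cite{BMNR} for a related use of displacements. The case $\alpha=\infty$ uses metric entropy~\cite{KT}, in the manner of Vitushkin and Kolmogorov's work on superpositions of smooth functions.

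\subsection{Outline of the proof}
Let $Q$ be a simple group of compactly supported homeomorphisms of an open interval containing $[F,F]$, and suppose $Q$ acts on $M$ by $C^1$ diffeomorphisms. The \emph{shadow} of $x\in M$ consists of those points $p$ of the interval for which $x$ is moved by elements supported arbitrarily near $p$.

We prove that shadows have bounded cardinality. If they do not, then many commuting subgroups move one point $x$ by a definite amount. Random products of their elements have small relative derivatives, while the images of $x$ must nearly collide because $M$ is finite dimensional. From two independent collisions we obtain commutators that move a point too little.

A shadow of maximal cardinality then provides a nonconstant continuous map from a ball in $M$ to the interval, compatible with the two actions. Restricting this map to a line segment reduces the problem to one--dimensional estimates.

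\subsection{Outline of the paper}
Sections~\ref{sec:prob} and~\ref{sec:background} contain the probabilistic and dynamical preliminaries. We prove the Finite Shadow Lemma in Section~\ref{sec:shadow}, and construct the groups for finite $\alpha$ in Section~\ref{sec:fast}. Section~\ref{sec:main} proves Theorem~\ref{thm:moduli} and the Main Theorem.

\section{Probabilistic estimates}\label{sec:prob}

In this section, $M$ is a compact connected Riemannian manifold of dimension $d$. For $g\in\Diff^1(M)$, let $\Lip(g)\ge1$ be the larger of the Lipschitz constants of $g$ and $g^{-1}$. The triangle inequality gives
\begin{equation}\label{eq:word}
\dist(g_1\cdots g_nx,x)\le\sum_{i=1}^n\Lip(g_1\cdots g_{i-1})\dist(g_ix,x).
\end{equation}

\subsection{Local Lipschitz constants}
\begin{defn}
For $\eta>0$, $g\in\Diff^1(M)$ and $x\in M$, let $\cost_\eta(g,x)$ be the least $R\ge0$ such that $g$ is $e^R$--Lipschitz on the open ball $B(x,\eta e^{-R})$.
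\end{defn}

\begin{lem}\label{lem:cost}
For $g,h\in\Diff^1(M)$ and $x\in M$, we have the following.
\begin{enumerate}
\item $\cost_\eta(g,x)\le\log\Lip(g)$.
\item $\cost_\eta(gh,x)\le\cost_\eta(g,hx)+\cost_\eta(h,x)$.
\item For each finite set $E\sse\Diff^1(M)$, there is an $\eta>0$ such that $\cost_\eta(f,y)\le1+\log^+\|D_yf\|$ for all $f\in E$ and $y\in M$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is clear. For (2), put $R=\cost_\eta(h,x)$ and $R'=\cost_\eta(g,hx)$, and note that $h$ maps $B(x,\eta e^{-R-R'})$ into $B(hx,\eta e^{-R'})$. For (3), choose $\eta$ by uniform continuity so that $\|D_zf\|\le e\|D_yf\|$ whenever $f\in E$ and $\dist(y,z)<3\eta$. Almost shortest paths between points of $B(y,\eta)$ stay in $B(y,3\eta)$, and the bound follows.
\end{proof}

\subsection{Random products of commuting diffeomorphisms}
The logarithm of the derivative of a product of $m$ diffeomorphisms can have order $m$. For commuting factors, symmetry improves this to $\sqrt m$ on average.

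\begin{lem}\label{lem:sqrt}
Let $T_1,\ldots,T_m\sse\Diff^1(M)$ be nonempty finite sets such that $T_i$ commutes elementwise with $T_j$ for $i\ne j$. Assume $\Lip(u)\le e^L$ for all $u\in\bigcup_iT_i$. Choose $X_i,Y_i\in T_i$ uniformly and all independently, and put $X=X_1\cdots X_m$ and $Y=Y_1\cdots Y_m$. Then for every $z\in M$,
\[
\bE\log^+\|D_{Xz}(YX^{-1})\|\le2L\sqrt{dm}.
\]
\end{lem}
\begin{proof}
Let $P$ be the space of inner products on $T_zM$. For $p,q\in P$, put $\Delta(p,q)=(\sum_j\log^2s_j)^{1/2}$, where $s_1,\ldots,s_d$ are the singular values of the identity map $(T_zM,p)\to(T_zM,q)$. This is a CAT(0) metric \cite[Chapter II.10]{BH}. Hence, for every quadrilateral in $P$, the sum of the squares of the two diagonals is at most the sum of the squares of the four sides.

Consider a map $\{0,1\}^m\to P$ that sends adjacent vertices to points at distance at most $c$. Then the mean squared distance between the images of antipodal vertices $v$ and $\bar v$ is at most $mc^2$. This is Enflo's inequality. It follows by induction on $m$, by averaging over the quadrilaterals $(v,0),(\bar v,0),(\bar v,1),(v,1)$ with $v\in\{0,1\}^{m-1}$.

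For a diffeomorphism $g$, let $p(g)\in P$ be the pullback of the Riemannian metric by $D_zg$. The singular values defining $\Delta(p(g),p(h))$ are those of $D_{gz}(hg^{-1})$. Now fix all $X_i$ and $Y_i$, and map $v\in\{0,1\}^m$ to $p(Z_1\cdots Z_m)$, where $Z_i=X_i$ if $v_i=0$ and $Z_i=Y_i$ otherwise. By commutativity we may take $c=2L\sqrt d$. Exchanging $X_i$ and $Y_i$ for some indices $i$ does not change the joint law, so
\[
\bE\,\Delta(p(X),p(Y))^2\le4L^2dm.
\]
The lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Free coordinates}
Let $T$ and $A$ be finite sets, and let $\sim$ be an equivalence relation on $T^A$. We say that $\lambda\in A$ is \emph{free} for $X\in T^A$ if for each $u\in T$ there is an $X'\sim X$ with $X'_\lambda=u$.

\begin{lem}\label{lem:free}
Suppose $\sim$ has at most $N$ classes, and let $s>0$. Then the proportion of $X\in T^A$ having at least $s$ non-free coordinates is at most $Ne^{-s/\#T}$.
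\end{lem}
\begin{proof}
The class of such an $X$ omits a value in each of at least $s$ coordinates. It therefore occupies a proportion at most $(1-1/\#T)^s$ of $T^A$.
\end{proof}

\section{Groups acting on the interval}\label{sec:background}

From now on, $I=[-1,4]$. We write $[g,h]=ghg^{-1}h^{-1}$ and $G'=[G,G]$. A homeomorphism is \emph{compactly supported in} an open set if it is the identity outside a compact subset of that set.

\subsection{Thompson's group}
By Ghys--Sergiescu~\cite{GS}, the standard action of $F$ is topologically conjugate to an action by elements of $\Diff_0^\infty(I)$. We identify $F$ with this smooth copy. An \emph{$F$--interval} is a nondegenerate compact interval $J\sse\Int I$ whose endpoints correspond to dyadic rationals under the conjugacy. We let $F_J$ be the group of elements of $F$ that are the identity outside $J$.

We use the following standard facts~\cite{CFP}. The group $F$ has two generators. The group $F'$ is infinite and simple, and consists of the elements compactly supported in $\Int I$. For each $n$, it is transitive on increasing $n$--tuples of dyadic points of $\Int I$. An element of $F'$ that fixes both endpoints of an $F$--interval can be replaced by the identity on that interval, or off it, without leaving $F'$. Finally, the action of $F_J$ on $J$ is conjugate to that of $F$ on $I$.

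Finitely generated linear groups are residually finite, by Mal'cev's Theorem. Hence \emph{every finite dimensional linear representation of $F$ is trivial on $F'$}.

\subsection{Admissible groups}
\begin{defn}
A group $Q$ of homeomorphisms of $I$ is \emph{admissible} if it is simple, contains $F'$, and consists of elements compactly supported in $\Int I$. For a nonempty open interval $V\sse\Int I$, we let $Q_V$ be the group of elements of $Q$ compactly supported in $V$.
\end{defn}

\begin{lem}[{\cite[Lemma 6.4]{KK}}]\label{lem:chain}
Suppose $G$ is generated by $F$ and finitely many homeomorphisms compactly supported in $\Int I$. Then $G'$ is admissible.
\end{lem}

The cited lemma gives the simplicity of $G'$. Its elements are compactly supported because the groups of germs of $G$ at the endpoints are abelian.

\begin{lem}\label{lem:local}
Let $Q$ be admissible, and let $V\sse\Int I$ be a nonempty open interval.
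\begin{enumerate}
\item The group $Q_V$ is simple and nonabelian, and all of its finite dimensional linear representations are trivial.
\item If $\mathcal U$ is a cover of $V$ by open subintervals, then the groups $Q_W$ with $W\in\mathcal U$ generate $Q_V$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $g,h\in Q_V$ with $h\ne1$, and write $g=\prod_i q_ih^{\pm1}q_i^{-1}$ with $q_i\in Q$. Choose $c\in F'$ that is the identity on the supports of $g$ and $h$, and that maps the closed supports of all the $q_i$ into $V$. Conjugating the expression by $c$ shows that $g$ lies in the normal closure of $h$ in $Q_V$. So $Q_V$ is simple. It contains some $F_J$, and a linear representation must kill $F_J'$.

(2) By compactness of supports and induction, it suffices to treat the case $V=W_1\cup W_2$, where $\inf W_1<\inf W_2<\sup W_1<\sup W_2$. An element $g\in Q_V$ is supported in some interval $[x,y]$ with $x\in W_1$ and $y\in W_2\setminus W_1$. Choose $c\in F'\cap Q_{W_1}$ with $c(x)\in W_2$. Then $cgc^{-1}\in Q_{W_2}$.
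\end{proof}

\subsection{Compactly supported affine actions}
The next fact is well known; compare~\cite{Tsuboi}.

\begin{lem}\label{lem:affine}
For each bounded open interval $U$, the orientation preserving affine group has a $C^\infty$ action on $\bR$ that is trivial outside $U$, and that is conjugate on $U$ to the standard action by an increasing diffeomorphism.
\end{lem}
\begin{proof}
Choose an increasing diffeomorphism $\bR\to U$ such that, for large $|x|$, the image of $x$ is at distance $y=1/\log\log|x|$ from the nearer endpoint. In the coordinate $y$, we have
\[
x\partial_x=-y^2e^{-1/y}\partial_y,\qquad \partial_x=\pm\exp(-e^{1/y})\cdot x\partial_x.
\]
Both vector fields therefore extend smoothly by zero.
\end{proof}

\section{The Finite Shadow Lemma}\label{sec:shadow}

In this section, $Q$ is an admissible group, $M$ is a compact manifold, and $\rho\colon Q\to\Diff^1(M)$ is a homomorphism. We abbreviate $\rho(g)x$ to $gx$, and $\Lip(\rho(g))$ to $\Lip(g)$.

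\begin{defn}
The \emph{shadow} $S(x)$ of a point $x\in M$ is the set of $p\in\Int I$ such that, for every open interval $V\sse\Int I$ containing $p$, the group $Q_V$ does not fix $x$.
\end{defn}

\begin{lem}[Finite Shadow Lemma]\label{lem:shadow}
We have $\sup_{x\in M}\#S(x)<\infty$.
\end{lem}

Being infinite and simple, $Q$ preserves each component of $M$. So we may assume that $M$ is connected, of dimension $d$, and that $\rho$ is nontrivial and hence injective. We fix a Riemannian metric on $M$.

\subsection{First properties of shadows}
\begin{lem}\label{lem:basic}
Let $x\in M$, and let $V\sse\Int I$ be a nonempty open interval.
\begin{enumerate}
\item $S(gx)=gS(x)$ for all $g\in Q$.
\item The group $Q_V$ fixes $x$ if and only if $S(x)\cap V=\varnothing$. In particular, the set of points whose shadow meets $V$ is open.
\item If $\rho(Q)\le\Diff^k(M)$ and $S(x)\cap V=\varnothing$, then every element of $\rho(Q_V)$ has the same $k$--jet at $x$ as the identity.
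\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from $gQ_Vg^{-1}=Q_{gV}$, and part (2) from Lemma~\ref{lem:local}(2). The group of invertible $k$--jets fixing $x$ is linear, as it acts faithfully on the $k$--jets of functions at $x$. So part (3) follows from Lemma~\ref{lem:local}(1).
\end{proof}

\subsection{Points of definite displacement}\label{ss:core}
For the rest of this section, we fix an open interval $V$ with closure in $\Int I$, an $F$--interval $J\sse V$, and a finite generating set $\Sigma$ of $H=F_J$. We also fix $a\in F'\cap Q_V$ such that $a^{-1}(J)\sse\Int J$ and such that $a$ has exactly one fixed point in $J$. Define a continuous function on $M$ by
\[
\delta(x)=\max_{s\in\Sigma}\dist(sx,x).
\]
If $g\in Q$ is the identity on $V$, then $g$ commutes with $a$ and with $H$, and hence
\begin{equation}\label{eq:commute}
\delta(x)/\Lip(g)\le\delta(gx)\le\Lip(g)\,\delta(x).
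\end{equation}

\begin{lem}\label{lem:thurston}
For each $\epsilon>0$, there is an $r>0$ such that $\delta(x)<r$ implies $\delta(ax)\le\epsilon\delta(x)$.
\end{lem}
\begin{proof}
Otherwise there is a sequence $x_n\to y$ with $\delta(x_n)\to0$ and $\delta(ax_n)>\epsilon\delta(x_n)$. The group $H$ fixes $y$, so every element of $H'$ has derivative equal to the identity at $y$. In a convex chart at $y$, put $v_n(g)=gx_n-x_n$ for $g\in H'$ and for large $n$. By \eqref{eq:word}, we have $v_n(g)=O(\delta(x_n))$. Applying the mean value inequality to $g-\mathrm{Id}$ between $x_n$ and $hx_n$, we get
\[
v_n(gh)=v_n(g)+v_n(h)+o(\delta(x_n))\qquad\text{for all }g,h\in H'.
\]
Since $H'$ is perfect, it follows that $v_n(g)=o(\delta(x_n))$ for each $g\in H'$. But $a^{-1}\Sigma a\sse H'$, so
\[
\delta(ax_n)\le\Lip(a)\max_{s\in\Sigma}\dist(a^{-1}sax_n,x_n)=o(\delta(x_n)).
\]
This is a contradiction.
\end{proof}

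Let $\delta_0$ be a value of $r$ that works for $\epsilon=1/2$, and define
\[
K=\{x\in M\mid\delta(a^jx)\ge\delta_0\text{ for all }j\ge0\}.
\]
If $x\notin K$, then $\delta(a^jx)$ tends to zero, and by Lemma~\ref{lem:thurston} it does so faster than every exponential. Therefore,
\begin{equation}\label{eq:K}
x\in K\iff\text{there is a }c>0\text{ such that }\delta(a^jx)\ge c^{j+1}\text{ for all }j\ge0.
\end{equation}
This description lets us combine any number of conjugates of $H$ without losing the constant $\delta_0$.

\begin{lem}\label{lem:core}
\begin{enumerate}
\item If $g\in Q$ is the identity on $V$, then $gK=K$.
\item Let $c_1,\ldots,c_\nu\in Q$ be such that the intervals $V_i=c_iV$ are pairwise disjoint, and suppose that some shadow has at least $\nu$ points. Put
\[
O=\{x\in M\mid\delta(c_i^{-1}x)>0\text{ for all }i\},\qquad b=\prod_ic_iac_i^{-1}.
\]
Then $O\ne\varnothing$. Moreover, for $x\in O$, every subsequential limit of $(b^{-j}x)_{j\ge0}$ lies in $\bigcap_ic_iK$.
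\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from \eqref{eq:commute} and \eqref{eq:K}.

For (2), write $H_i=c_iHc_i^{-1}$, $a_i=c_iac_i^{-1}$ and $\delta_i(x)=\delta(c_i^{-1}x)$. By transitivity and Lemma~\ref{lem:basic}(1), there is a point whose shadow meets every $V_i$. Since $H_i$ normally generates $Q_{V_i}$, we can move this point by an element of $Q_{V_i}$ so that it is not fixed by $H_i$. The new shadow still meets all the intervals, and the fixed sets of the other groups $H_j$ are invariant under this move. Doing this for each $i$ in turn gives a point of $O$.

By \eqref{eq:commute}, there is a $C\ge1$ such that $\delta_i(b^jy)\le C^j\delta_i(a_i^jy)$ for all $i$, all $j\ge0$ and all $y\in M$. Lemma~\ref{lem:thurston} then gives an $r>0$ such that $\delta_i(y)<r$ implies $\delta_i(by)\le\delta_i(y)/2$. Let $x\in O$. If $\delta_i(b^{-j}x)<r$, then $\delta_i(x)\le2^{-j}r$, which is false for large $j$. So a subsequential limit $z$ satisfies $\delta_i(b^jz)\ge r$ for all $j\ge0$. It follows that $\delta_i(a_i^jz)\ge C^{-j}r$, and \eqref{eq:K} gives $c_i^{-1}z\in K$.
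\end{proof}

\subsection{Resampling}
We now suppose, for a contradiction, that the cardinalities of shadows are unbounded.

As $Q_V$ is perfect, there is a finite set $T\sse Q_V$ containing $1$ such that each element of $\Sigma$ is a product of commutators of elements of $T$. By \eqref{eq:word}, there is a $\kappa>0$ such that
\begin{equation}\label{eq:kappa}
\max_{u,v\in T}\dist([u,v]z,z)\ge\kappa\qquad\text{for all }z\in K.
\end{equation}
Put $\tau=\#T$ and $\theta=1/(20\tau)$. Choose $t,h_0,h_1\in F'$ so that the intervals $t^jV$, $j\in\bZ$, are pairwise disjoint, and so that $h_0V$ and $h_1V$ are disjoint subsets of $V$. For a binary word $w=i_1\cdots i_l$, put $h_w=h_{i_1}\cdots h_{i_l}$.

The argument has two parameters $l,n\ge1$. We set $m=2^l$, and \emph{the constants $C_1,C_2,C_3$ below are independent of $l$ and $n$}. Let
\[
\Lambda=\{0,1\}^l\times\{1,\ldots,n\},\qquad c_\lambda=t^jh_w\quad\text{for }\lambda=(w,j)\in\Lambda.
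\]
The $mn$ intervals $V_\lambda=c_\lambda V$ are pairwise disjoint, and
\begin{equation}\label{eq:conj}
\log\Lip(c_\lambda)\le C_1(n+l).
\end{equation}
By Lemma~\ref{lem:core}(2), we can choose a point $x\in\bigcap_\lambda c_\lambda K$.

We identify $X\in T^\Lambda$ with the element $\prod_\lambda c_\lambda X_\lambda c_\lambda^{-1}$ of $Q$. Thus
\[
X=\prod_{j=1}^nt^jX[j]t^{-j},\qquad\text{where }X[j]=\prod_{w\in\{0,1\}^l}h_wX_{(w,j)}h_w^{-1}.
\]
The elements $X'[j]X[j]^{-1}$, for $X,X'\in T^\Lambda$, range over a finite set that depends on $l$ but not on $n$. Let $\eta=\eta(l)$ be given by Lemma~\ref{lem:cost}(3) for this set, and define
\[
\Cost(X,X')=\cost_\eta(X'X^{-1},Xx).
\]
This function satisfies the triangle inequality, by Lemma~\ref{lem:cost}(2).

Let $X$ and $Y$ be independent uniform elements of $T^\Lambda$. For $A\sse\Lambda$, let $X^A$ agree with $Y$ on $A$ and with $X$ off $A$.

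\begin{lem}\label{lem:resample}
For every $A\sse\Lambda$, we have
\[
\bE\left(\Cost(X,X^A)+\Cost(X^A,X)\right)\le C_2\,nl\sqrt m.
\]
\end{lem}
\begin{proof}
The pairs $(X,X^A)$ and $(X^A,X)$ have the same law, so it suffices to bound the first term. Put $g_j=X^A[j]X[j]^{-1}$. Then
\[
X^AX^{-1}=t^n(g_nt^{-1})(g_{n-1}t^{-1})\cdots(g_1t^{-1}).
\]
We apply Lemma~\ref{lem:cost} along this word, starting from $Xx$. The powers of $t$ contribute at most $2n\log\Lip(t)$. The letter $g_j$ is applied at the point $X[j]z_j$, where
\[
z_j=t^{-j}\prod_{i<j}\left(t^iX^A[i]t^{-i}\right)\prod_{i>j}\left(t^iX[i]t^{-i}\right)x,
\]
and so it contributes at most $1+\log^+\|D_{X[j]z_j}g_j\|$.

Condition on all coordinates of $X$ and $Y$ other than those of the form $(w,j)\in A$. This determines $z_j$. The pair $(X[j],X^A[j])$ is then as in Lemma~\ref{lem:sqrt}, where the set indexed by $w$ is $h_wTh_w^{-1}$ if $(w,j)\in A$, and is a single element of that set otherwise. We may take $L=O(l)$. Hence the expected contribution of $g_j$ is $O(l\sqrt m)$.
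\end{proof}

\subsection{Two independent collisions}
We set
\[
R=C_2\,nl\sqrt m/\theta,\qquad\epsilon=\exp\left(-\frac{\theta mn}{2d\tau}\right).
\]

\begin{lem}\label{lem:collision}
For all sufficiently large $n$, there exist $\lambda\in\Lambda$, a point $y\in c_\lambda K$, and sets $A_1,A_2\sse\Lambda$ with $A_1\cap A_2=\{\lambda\}$, such that for each $u\in T$ and $i\in\{1,2\}$ some element $g=g_{u,i}\in Q$ satisfies the following:
\begin{enumerate}[(i)]
\item $g$ is the identity outside $\bigcup_{\lambda'\in A_i}V_{\lambda'}$, and agrees with $c_\lambda uc_\lambda^{-1}$ on $V_\lambda$;
\item $\dist(gy,y)\le\epsilon$;
\item $\cost_\eta(g,y)\le2R$ and $\cost_\eta(g^{-1},gy)\le2R$.
\end{enumerate}
\end{lem}
\begin{proof}
Partition $M$ into at most $C_3\epsilon^{-d}$ pieces of diameter at most $\epsilon$. Given $Y$ and $A$, call $X$ \emph{$A$--good} if
\[
\Cost(X,X^A)+\Cost(X^A,X)\le R.
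\]
For each fixed $A$, this fails with probability at most $\theta$, by Lemma~\ref{lem:resample} and Markov's inequality.

Write $X\sim_AX'$ if $X$ and $X'$ agree off $A$, the points $Xx$ and $X'x$ lie in the same piece, and both or neither of $X$ and $X'$ are $A$--good. Once $Y$ and the coordinates off $A$ are fixed, this is an equivalence relation on $T^A$ with at most $2C_3\epsilon^{-d}$ classes. By Lemma~\ref{lem:free}, the probability that $X$ has at least $\theta mn$ non-free coordinates in $A$ is at most
\[
2C_3\epsilon^{-d}e^{-\theta mn/\tau}=2C_3e^{-\theta mn/(2\tau)}.
\]
This is at most $\theta$ for large $n$. So for each $A$, the expected number of non-free coordinates in $A$ is at most $2\theta mn$.

Now choose a uniform subset $A\sse\Lambda$ and a uniform element $\lambda\in\Lambda$, independently of each other and of $X$ and $Y$. Put
\[
A_1=A\cup\{\lambda\},\qquad A_2=(\Lambda\setminus A)\cup\{\lambda\}.
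\]
Each pair $(A_i,\lambda)$ has the law of $(A,\lambda)$ conditioned on the event $\lambda\in A$, which has probability $1/2$. Hence $\lambda$ fails to be free for $X$ with respect to $\sim_{A_i}$ with probability at most $4\theta$. On the other hand, $X_\lambda=1$ with probability $1/\tau=20\theta$, which exceeds $2(\theta+4\theta)$. We can therefore fix an outcome in which $X_\lambda=1$ and in which, for both values of $i$, the element $X$ is $A_i$--good and $\lambda$ is free for $X$ with respect to $\sim_{A_i}$.

Put $y=Xx$. Since $X$ is the identity on $V_\lambda$, Lemma~\ref{lem:core}(1) gives $y\in c_\lambda K$. Given $u$ and $i$, choose $X'\sim_{A_i}X$ with $X'_\lambda=u$, and let $g=X'X^{-1}$. Then (i) and (ii) hold. Both $X$ and $X'$ are $A_i$--good, and $X^{A_i}=(X')^{A_i}$. So (iii) follows from the triangle inequality.
\end{proof}

\begin{proof}[Proof of the Finite Shadow Lemma]
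Since $m=2^l$, we can fix $l$ so large that
\[
8C_2\,l\sqrt m/\theta+C_1<\theta m/(2d\tau).
\]
This also fixes $\eta$. Put $L=e^{2R}$. Then
\begin{equation}\label{eq:limit}
e^{C_1(n+l)}L^4\epsilon\to0\qquad\text{as }n\to\infty.
\end{equation}
Take $n$ so large that Lemma~\ref{lem:collision} applies and $4L^4\epsilon<\eta/(2L)$. By (ii) and (iii), each map $h=g_{u,i}^{\pm1}$ is $L$--Lipschitz on $B(y,\eta/(2L))$ and moves $y$ by at most $L\epsilon$. Thus
\[
\dist(hz,y)\le L\dist(z,y)+L\epsilon
\]
for all $z$ in this ball, and a product of four such maps moves $y$ by at most $4L^4\epsilon$.

Since $A_1\cap A_2=\{\lambda\}$, property (i) gives
\[
[g_{u,1},g_{v,2}]=c_\lambda[u,v]c_\lambda^{-1}\qquad\text{for all }u,v\in T.
\]
We apply \eqref{eq:kappa} at the point $c_\lambda^{-1}y\in K$ and use \eqref{eq:conj} to obtain $\kappa\le4e^{C_1(n+l)}L^4\epsilon$. This contradicts \eqref{eq:limit}.
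\end{proof}

\subsection{Consequences of the Finite Shadow Lemma}
\begin{proof}[Proof of Corollary~\ref{cor:analytic}]
The group $Q=F'$ is admissible. For each point $x$, there is an open interval $W$ disjoint from $S(x)$. By Lemma~\ref{lem:basic}(3) and analyticity, $Q_W$ acts trivially on the component containing $x$. By simplicity, so does $Q$.
\end{proof}

We will use the Finite Shadow Lemma in the following form.

\begin{prop}\label{prop:coordinate}
If $\rho$ is nontrivial, then there exist an open set $B\sse M$, identified by a smooth chart with a convex open subset of $\bR^d$, an open interval $W\sse\Int I$, and a nonconstant continuous map $\sigma\colon B\to W$ such that
\[
S(x)\cap W=\{\sigma(x)\}\qquad\text{for all }x\in B.
\]
\end{prop}
\begin{proof}
Let $\nu$ be the largest cardinality of a shadow. We have $\nu\ge1$ by Lemma~\ref{lem:basic}(2). Choose $c_1=1,c_2,\ldots,c_\nu$ as in Lemma~\ref{lem:core}(2), and let $O$ and $b$ be as defined there. The shadow of a point $x$ of the open set $O$ meets each $V_i$, and so has exactly one point in each. Let $\sigma(x)$ be its point in $W=V_1=V$. The map $\sigma$ is continuous on $O$ by Lemma~\ref{lem:basic}(2). It takes values in $J$, since $H\le Q_U$ for every open interval $U\sse V$ containing $J$.

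The set $O$ is $H$--invariant, the map $\sigma$ is $H$--equivariant, and $H$ moves the unique fixed point of $a$ in $J$. So there is an $x\in O$ such that $a$ does not fix $\sigma(x)$. The sets
\[
S(b^{-j}x)\cap W=\{a^{-j}\sigma(x)\},\qquad j\ge0,
\]
are then pairwise distinct. By Lemma~\ref{lem:core}(2), a subsequence of $(b^{-j}x)$ converges to a point $z\in\bigcap_ic_iK\sse O$. Hence $\sigma$ is not constant on any neighborhood of $z$. We take for $B$ a small coordinate ball about $z$, or the interior of a half--ball if $z\in\partial M$.
\end{proof}

\section{A family of fast groups}\label{sec:fast}

\subsection{The construction}
Let $\ell=(\ell_i)_{i\ge1}$ be a nonincreasing sequence of integer powers of $2$ with $\sum_i\ell_i\le1/2$. Let $N=(N_i)_{i\ge1}$ be a sequence in $\{1,2,4,\ldots\}$. Define
\[
\phi_i(x)=\ell_1+\cdots+\ell_{i-1}+\ell_ix.
\]
The intervals $\phi_i[0,1]$ have disjoint interiors and lie in $[0,1/2]$. Choose $C^\infty$ diffeomorphisms $t_0,t_1,t_2$, compactly supported in $\Int I$, that satisfy
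\[
t_0(x)=x/2,\qquad t_1(x)=(x+1)/2,\qquad t_2(x)=x+2\qquad\text{on }[0,1].
\]
Since $\phi_i(0)$ is an integer multiple of $\ell_i$, the map $\phi_i$ agrees on $[0,1]$ with a word in $t_0$ and $t_1$.

Put
\[
U_0=(0.1,0.6),\qquad U_1=(0.4,0.9),\qquad p=0.3,\qquad q=0.7.
\]
For $j\in\{0,1\}$, Lemma~\ref{lem:affine} gives a smooth flow $b_j^s$ that moves the points of $U_j$ to the right, and a smooth diffeomorphism $a_j$, both trivial outside $U_j$, with $a_jb_j^sa_j^{-1}=b_j^{2s}$. Write $b_j=b_j^1$. After rescaling time, we may assume
\begin{equation}\label{eq:cross}
b_1b_0(p)>q.
\end{equation}
We define
\[
f_{j,i}=\phi_ib_j^{1/N_i}\phi_i^{-1},\qquad\tilde f_j=\prod_{i\ge1}f_{j,i},\qquad f_j=[\tilde f_j,t_2],
\]
and we consider the eleven--generator group
\[
G(\ell,N)=\langle F,t_0,t_1,t_2,a_0,a_1,b_0,b_1,\tilde f_0,\tilde f_1\rangle.
\]
Its commutator subgroup $Q(\ell,N)$ is admissible by Lemma~\ref{lem:chain}. The element $f_j\in Q(\ell,N)$ agrees with $\tilde f_j$ on $[0,1]$, and is the identity outside $[0,1/2]\cup[2,5/2]$. Each $f_{j,i}$ also lies in $Q(\ell,N)$, since it is conjugate in $G(\ell,N)$ to $b_j=[a_j,b_j]$.

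\begin{lem}\label{lem:regular}
Let $k\ge1$ be an integer, and let $\mu$ be a concave modulus.
\begin{enumerate}
\item The group $G(\ell,N)$ consists of bi-Lipschitz homeomorphisms.
\item If $N_i\ell_i^{k-1}\to\infty$, then $G(\ell,N)\le\Diff_0^k(I)$.
\item If $\inf_iN_i\ell_i^{k-1}\mu(\ell_i)>0$, then $G(\ell,N)\le\Diff_0^{k,\mu}(I)$.
\end{enumerate}
\end{lem}
\begin{proof}
Each of these classes is a group \cite[Appendix A]{KK}, so we only need to check $\tilde f_j$. The functions $u_i=f_{j,i}-\mathrm{Id}$ have disjoint supports. Since the flow is smooth, for each $r\ge0$ we have
\[
\|u_i^{(r)}\|_\infty=O(\ell_i^{1-r}/N_i).
\]
Moreover, the derivatives of the maps $f_{j,i}^{\pm1}$ are uniformly bounded. This proves (1), and it shows that $\sum_iu_i$ converges in the $C^k$ norm under the hypothesis of (2).

The hypothesis of (3) implies that of (2), and gives $\|u_i^{(k)}\|_\infty=O(\mu(\ell_i))$ and $\|u_i^{(k+1)}\|_\infty=O(\mu(\ell_i)/\ell_i)$. By concavity,
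\[
|u_i^{(k)}(x)-u_i^{(k)}(y)|\le C\mu(\ell_i)\min(1,|x-y|/\ell_i)\le C\mu(|x-y|),
\]
with $C$ independent of $i$. For given $x$ and $y$, at most two indices $i$ contribute.
\end{proof}

\subsection{A speed limit in every dimension}
The next proposition says that a condition of the same form as Lemma~\ref{lem:regular}(3) is necessary for an action on any compact manifold.

\begin{prop}\label{prop:speed}
Let $k\ge1$ be an integer, let $\omega$ be a concave modulus, and let $M$ be a compact manifold. If there is a nontrivial homomorphism $\rho\colon Q(\ell,N)\to\Diff^{k,\omega}(M)$, then there are numbers $r_i>0$ such that
\[
\sum_ir_i<\infty\qquad\text{and}\qquad\inf_iN_ir_i^{k-1}\omega(r_i)>0.
\]
\end{prop}
\begin{proof}
Write $Q=Q(\ell,N)$, and take $B$, $W$ and $\sigma$ from Proposition~\ref{prop:coordinate}. For $g\in F'$, replacing $\rho$ by $h\mapsto\rho(g^{-1}hg)$ replaces every shadow by its image under $g$. As $\sigma(B)$ is a nondegenerate interval, we may assume
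\[
[0,3]\sse\sigma(B)\sse W.
\]
Put $p_i=\phi_i(p)$ and $q_i=\phi_i(q)$.

\begin{claim*}
If $\sigma(x)=q_i$, then $\rho(f_0)$ has the $k$--jet of the identity at $x$. If $\sigma(x)=p_i$, then the same is true of $\rho(f_1)$.
\end{claim*}

Indeed, $f_0$ is the product of $f_{0,1}\cdots f_{0,i}\in Q_{(0,q_i)}$ and an element of $Q_{(q_i,3)}$. If $\sigma(x)=q_i$, then $S(x)$ misses both of these intervals, and Lemma~\ref{lem:basic}(3) applies. Likewise, $f_1$ is the product of $f_{1,1}\cdots f_{1,i-1}\in Q_{(0,p_i)}$ and an element of $Q_{(p_i,3)}$. This proves the claim.

We now use the Euclidean metric on $B$. Choose a compact line segment $\gamma\sse B$ with $[0,1]\sse\sigma(\gamma)$. For each $i$, choose a subsegment $\gamma_i$ with $\sigma(\gamma_i)=[p_i,q_i]$, and a point $x_i\in\gamma_i$ with $\sigma(x_i)=p_i$. Let $r_i>0$ be the distance from $x_i$ to $\sigma^{-1}(q_i)$. The segments $\gamma_i$ are disjoint because their images are, so
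\[
\sum_ir_i\le\sum_i|\gamma_i|\le|\gamma|.
\]

Let $i$ be large. The distance $r_i$ is then attained at a point $y_i\in B$, and $\sigma<q_i$ on the open ball $B_i=B(x_i,r_i)\sse B$. Apply Taylor's formula to $\rho(f_1)$ at $x_i$ and to $\rho(f_0)$ at $y_i$. All the points involved lie in a fixed compact neighborhood of $\gamma$ in $B$, so the claim gives a constant $C$, independent of $i$, such that
\[
|\rho(f_j)(z)-z|\le Cr_i^k\omega(r_i)\qquad\text{for }z\in B_i\text{ and }j\in\{0,1\}.
\]
By \eqref{eq:cross}, the word $w=f_1^{N_i}f_0^{N_i}$ sends $p_i$ into $(q_i,1]\sse W$. The shadow of $\rho(w)x_i$ contains $w(p_i)$, and hence $\rho(w)x_i\notin B_i$. So the path traced from $x_i$ by the $2N_i$ letters of $w$ leaves $B_i$. Summing the steps up to the first exit, we obtain
\[
r_i\le2N_iCr_i^k\omega(r_i).
\]
This is the required bound for all but finitely many $i$, which suffices.
\end{proof}

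\section{Proof of the Main Theorem}\label{sec:main}

\subsection{Proof of Theorem~\ref{thm:moduli}}
A concave modulus satisfies $\omega(cs)\le c\,\omega(s)$ for $c\ge1$. Hence $\mu/\omega$ is unbounded along the negative powers of $2$, and we can choose decreasing powers of two $s_j\le2^{-j-1}$, for $j\ge1$, with
\[
j2^{jk}\omega(s_j)\le\mu(s_j)\le1.
\]
Let $\ell$ list each $s_j$ exactly $2^{-j-1}/s_j$ times, and choose $N_i$ so that $1\le N_i\ell_i^{k-1}\mu(\ell_i)<2$. By Lemma~\ref{lem:regular}, the group $G=G(\ell,N)$ lies in $\Diff_0^{k,\mu}(I)$.

Suppose $G'$ has a nontrivial $C^{k,\omega}$ action, and let $r_i$ be as in Proposition~\ref{prop:speed}. If $\ell_i=s_j$ and $r_i\le2^js_j$, then
\[
N_ir_i^{k-1}\omega(r_i)\le2^{jk}N_is_j^{k-1}\omega(s_j)\le2/j.
\]
So for all large $j$, each index $i$ with $\ell_i=s_j$ has $r_i>2^js_j$. These indices contribute at least $1/2$ to $\sum_ir_i$ for each such $j$, which contradicts summability.\qed

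\subsection{H\"older regularities}\label{ss:holder}
Let $\beta>1$, and write $\beta=k+\tau$ with $k\in\bN$ and $\tau\in(0,1]$. Proposition~\ref{prop:speed}, with $\omega(s)=s^\tau$, shows that
\begin{equation}\label{eq:series}
Q(\ell,N)\in\GG^\beta\quad\Longrightarrow\quad\sum_iN_i^{-1/(\beta-1)}<\infty.
\end{equation}
Fix a sequence $\ell$ with $\ell_i\asymp1/(i\log^2(i+1))$, where $\asymp$ denotes equality up to bounded factors. Let $\alpha\ge1$.

\emph{The first set of the Main Theorem.} Take $N_i\asymp\ell_i^{1-\alpha}\log(i+2)$. Lemma~\ref{lem:regular} gives $G(\ell,N)\le\Diff_0^\alpha(I)$. Since $N_i=i^{\alpha-1+o(1)}$, the series in \eqref{eq:series} diverges for every $\beta>\alpha$.

\emph{The second set, for $\alpha>1$.} Take $N_i\asymp i^{\alpha-1}$. For $1\le\beta<\alpha$, we have $N_i\ell_i^{\beta-1}\to\infty$, and so $G(\ell,N)\le\Diff_0^\beta(I)$. The series in \eqref{eq:series} diverges for $\beta=\alpha$.

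\emph{The second set, for $\alpha=1$.} Take $N_i=1$, so that $G(\ell,N)$ is bi-Lipschitz. Every countable subgroup $\{g_1,g_2,\ldots\}$ of $\Diff^1(M)$ lies in $\Diff^{1,\omega}(M)$ for some concave modulus $\omega$. Indeed, each $g_j$ is $C^{1,\omega_j}$ for some concave modulus $\omega_j$, and we may take $\omega(s)=s+\sum_j2^{-j}\min(\omega_j(s),1)$. If $Q(\ell,N)$ belonged to $\GG^1$, then Proposition~\ref{prop:speed} would give a sequence $r_i\to0$ with $\inf_i\omega(r_i)>0$. This is absurd.

By Remark~\ref{rem:radial}, in each case both $G(\ell,N)$ and $Q(\ell,N)$ belong to the desired set for every $M$.

\subsection{Continua of examples}
Let $G$ be one of the groups just constructed for $\alpha$. For $\gamma>\alpha$, let $G_\gamma$ be the first group of Section~\ref{ss:holder} for the exponent $\gamma$, conjugated by an affine map so as to be supported in $[0,1]$. The group $\widehat G_\gamma=\langle G,G_\gamma\rangle$ has the same regularity as $G$. Its commutator subgroup contains $G'$, and is simple by Lemma~\ref{lem:chain}. So $\widehat G_\gamma$ and $\widehat G_\gamma'$ lie in the same set of the Main Theorem as $G$.

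Choose $t\in F'$ such that $[0,1]$, $t[0,1]$ and $t^2[0,1]$ are pairwise disjoint. Let $P_\gamma\le\widehat G_\gamma'$ be generated by the elements $[g,t]$ and $[g,t^2]$, where $g$ runs over a finite generating set of $G_\gamma$. We have $[[g,t],[h,t^2]]=[g,h]$, and conjugation by $[g,t]$ acts on $G_\gamma$ as conjugation by $g$. Hence
\[
G_\gamma'\le P_\gamma\le\Diff_0^\gamma(I),
\]
and $\gamma=\sup\{\beta\mid P_\gamma\in\GG^\beta\}$ is determined by the isomorphism type of $P_\gamma$.

A countable group has only countably many finitely generated subgroups. So each isomorphism type occurs among the groups $\widehat G_\gamma'$ for only countably many $\gamma$. These groups, and hence also the groups $\widehat G_\gamma$, fall into continuum many isomorphism types. This proves part (1) of the Main Theorem.

\subsection{Infinite regularity}
Part (2) needs a different construction. We will define one abstract group with a family of actions, whose regularity improves as their Lipschitz constants grow.

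We begin with an action having wandering intervals, following the method of~\cite{GS}. Let $\psi_0\colon[0,1]\to[0,1/3]$ and $\psi_1\colon[0,1]\to[2/3,1]$ be increasing $C^\infty$ diffeomorphisms, each of which is a translation near $0$ and near $1$. Let $\WW$ be the set of finite binary words. For $w=i_1\cdots i_n$, put $|w|=n$ and $\psi_w=\psi_{i_1}\cdots\psi_{i_n}$. With $U=(1/3,2/3)$, the intervals $\psi_w(U)$ are pairwise disjoint; we call them \emph{gaps}. Define homeomorphisms $g_0$ and $g_1$ of $[0,1]$ by the rules
\begin{align*}
g_0&\colon\quad00\to00,\quad01\to010,\quad10\to011,\quad11\to1,\\
g_1&\colon\quad000\to00,\quad001\to010,\quad01\to011,\quad1\to1.
\end{align*}
Here, a rule $v\to v'$ means that the map equals $\psi_{v'}\psi_v^{-1}$ on $\psi_v[0,1]$. Two consecutive such intervals are separated by a gap $\psi_u(U)$, and their images are separated by a gap $\psi_{u'}(U)$. On $\psi_u(U)$, we use the map $\psi_{u'}\psi_u^{-1}$.

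The rule to the left of this gap has $v=u01^j$ and $v'=u'01^{j'}$ for some $j,j'\ge0$. Near $x=1$, we then have $\psi_v(x)=\psi_u(x-2/3)$ and $\psi_{v'}(x)=\psi_{u'}(x-2/3)$. So the map equals $\psi_{u'}\psi_u^{-1}$ on both sides of the left endpoint of the gap. The right endpoint is similar, and the map is the identity near $0$ and $1$. Thus $\Gamma=\langle g_0,g_1\rangle\le\Diff_0^\infty(I)$. This group permutes the gaps by maps of the form $\psi_{w'}\psi_w^{-1}$, and so acts on $\WW$. The element $g_w=g_{i_1}\cdots g_{i_n}$ sends the word $01$ to $01w$.

Let $\zeta>1$ be transcendental. The wreath product $\bZ\wr\bZ=\langle a,b\rangle$ embeds into the affine group by $a(x)=\zeta x$ and $b(x)=x+1$, and so acts on $U$ by Lemma~\ref{lem:affine}. Transporting this action to each gap by $\psi_w$, we obtain a faithful action $\pi_\zeta$ on $I$ of the unrestricted wreath product
\[
(\bZ\wr\bZ)^{\WW}\rtimes\Gamma.
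\]
This abstract group does not depend on $\zeta$. We regard $a$ and $b$ as elements of the factor indexed by $01$. For $\xi\in\{0,1\}^{\WW}$, define
\[
c_w=g_wa^{-|w|},\qquad f_\xi=\prod_{w\in\WW}c_wb^{\xi_w}c_w^{-1},\qquad G_\xi=\langle g_0,g_1,a,b,f_\xi\rangle.
\]
The coordinate of $c_w^{-1}f_\xi c_w$ at $01$ is $b^{\xi_w}$. Hence
\begin{equation}\label{eq:bit}
[c_w^{-1}f_\xi c_w,a]=[b,a]^{\xi_w}.
\end{equation}
For $|w|=n\ge1$, the left side is a word of length at most $12n$ in the five generators. Note that $[b,a]\ne1$.

\begin{lem}\label{lem:allk}
For every $\xi$ and every integer $k\ge1$, the group $G_\xi$ embeds into $\Diff_0^k(I)$.
\end{lem}
\begin{proof}
Under $\pi_\zeta$, the first four generators are smooth. Let $\varphi^s$ be the translation flow on $U$, which does not depend on $\zeta$. If $\xi_w=1$, then the term of $f_\xi$ indexed by $w$ acts as $\psi_{01w}\varphi^s\psi_{01w}^{-1}$ with $s=\zeta^{-|w|}$. By the chain rule, the derivatives of $\psi_{01w}^{\pm1}$ of order at most $k+1$ grow at most exponentially in $|w|$. So this term is within $C^{|w|+1}\zeta^{-|w|}$ of the identity in the $C^k$ norm, where $C$ depends on $k$ but not on $\zeta$ or $w$. The terms have disjoint supports. Therefore $\pi_\zeta(f_\xi)$ is a $C^k$ diffeomorphism as soon as $\zeta>C$.
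\end{proof}

We give $\{0,1\}^{\WW}$ the uniform product measure.

\begin{lem}\label{lem:entropy}
For almost every $\xi$, the element $[b,a]$ lies in the kernel of every $C^\infty$ action of $G_\xi$ on a compact manifold.
\end{lem}
\begin{proof}
Let $M$ be a compact $d$--manifold. Fix an embedding of $M$ into a Euclidean space and a finite atlas, and use them to measure distances and $C^k$ norms. Given an integer $L\ge2$, choose $k$ so large that
\[
L^{12d/k}<2.
\]
For $A\in\bN$, let $\Xi(M,L,A)$ be the set of $\xi$ for which there is a homomorphism $\rho\colon G_\xi\to\Diff^\infty(M)$ with the following properties:
\begin{itemize}
\item the images of the five generators and of their inverses are $L$--Lipschitz, and have $C^k$ norm at most $A$;
\item $\rho([b,a])$ moves some point by more than $1/L$.
\end{itemize}
There are only countably many compact manifolds up to diffeomorphism, so it suffices to show that each set $\Xi(M,L,A)$ is null.

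Let $n\ge1$ and $\epsilon=L^{-12n-1}$. Suppose $\rho$ and $\rho'$ are such homomorphisms for $\xi$ and $\xi'$, and that the corresponding images of the generators and their inverses are uniformly $\epsilon$--close. The two images of a word of length at most $12n$ are then within $L^{12n}\epsilon=1/L$ of each other. By \eqref{eq:bit}, this forces $\xi_w=\xi_w'$ for all $w$ of length $n$.

By Kolmogorov--Tikhomirov~\cite{KT}, a $C^k$--bounded set of functions on a $d$--dimensional cube can be covered by $\exp(O(\epsilon^{-d/k}))$ sets of uniform diameter at most $\epsilon$. We apply this in each chart to the coordinates of our ten maps. It follows that the restrictions of the elements of $\Xi(M,L,A)$ to the words of length $n$ take at most $\exp(CL^{12nd/k})$ values, with $C$ independent of $n$. The outer measure of $\Xi(M,L,A)$ is therefore at most
\[
\exp(CL^{12nd/k})\cdot2^{-2^n},
\]
which tends to zero.
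\end{proof}

By Lemmas~\ref{lem:allk} and~\ref{lem:entropy} and Remark~\ref{rem:radial}, there are continuum many $\xi$ such that $G_\xi\in\bigcap_{\beta<\infty}\GG^\beta(M)\setminus\GG^\infty$ for every $M$. By \eqref{eq:bit}, the group $G_\xi$ together with its five generators determines $\xi$. A countable group has only countably many $5$--tuples of elements, so we obtain continuum many isomorphism types. This completes the proof of the Main Theorem.

\section{Further questions}

Our method does not produce simple groups when $\alpha=\infty$. Nor does it separate $C^{k,\mathrm{Lip}}$ from $C^{k+1}$, a problem addressed in dimension one by Mann and Wolff~\cite{MW}.

\begin{que}
\begin{enumerate}
\item Does $\bigcap_{\beta<\infty}\GG^\beta(I)\setminus\GG^\infty$ contain a simple group?
\item For $k\ge1$, does some finitely generated subgroup of $\Diff_0^{k,\mathrm{Lip}}(I)$ lie outside $\GG^{k+1}$?
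\end{enumerate}
\end{que}

The bound in the Finite Shadow Lemma depends on the action. The diagonal action of $F'$ on a $d$--dimensional torus has shadows with $d$ points.

\begin{que}
In the Finite Shadow Lemma, is it always true that $\#S(x)\le\dim M$?
\end{que}

\end{document}
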